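# The Anderson model has no ballistic transport

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Anderson model on $\mathbb Z^d$ has zero asymptotic velocity almost surely. This holds in every dimension and for every single-site law that is not a point mass. In particular the Drude weight vanishes, which answers a question of Klein and Müller. For the uniform law and laws comparable to it, at every disorder strength, we prove that the mean square displacement is $O(t^{2-\alpha})$ for some $\alpha>0$.

## 1. Introduction

Let $H=A+V$ on $\ell^2(\mathbb Z^d)$, where $(A\psi)(x)=\sum_{|y-x|=1}\psi(y)$ and $V=(V_x)$ is a real random potential. In the Anderson model the $V_x$ are i.i.d. Put
$$\langle x^2\rangle_\psi(t)=\sum_x|x|^2\,|(e^{-itH}\psi)(x)|^2 .$$
If $|x|\psi\in\ell^2$, this is $O(t^2)$ for every potential. Growth of order $t^2$ is called ballistic. For weak disorder and $d\ge3$, the growth is conjectured to be of order $t$ [1]. We address the more basic problem of showing that arbitrarily weak disorder destroys ballistic motion.

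In linear response theory, the problem is to show that the conductivity measure has no atom at frequency zero. Equivalently, the current should be orthogonal to the kernel of the Liouvillian. Klein and Müller [2] showed that there is no atom in the region of complete localization, and stated the remaining case as an open question.

### Previous results

- The displacement is bounded in the regimes of dynamical localization: $d=1$, large disorder, and energies near the spectral edges [3, 4]. Edge localization for Bernoulli potentials in all dimensions was obtained recently in [5].
- Simon [6] proved that pure point spectrum implies $\langle x^2\rangle_\psi(t)=o(t^2)$. Pure point spectrum alone gives no power saving [7]. A 2026 preprint [8] announces pure point spectrum for $d=2$ and the uniform law at every disorder, which gives $o(t^2)$ in that case.
- At small coupling $\lambda$, Erdős, Salmhofer and Yau [9] and Black, Drogin and Hernández [10] proved forms of diffusion up to times $\lambda^{-2-c}$. These results do not give $o(t^2)$ at fixed $\lambda$.
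- For $d\ge3$ and weak uniform disorder, the preprint [11] announces an interval of absolutely continuous spectrum. Arguments based on localization cannot apply there. On regular trees, the weakly disordered model is in fact ballistic [12].

To my knowledge, no $o(t^2)$ bound was known for $d\geq3$ at weak disorder.

### New results

**Theorem 1.** Let $d\ge1$, and let the $V_x$ be i.i.d. with any law that is not a point mass. More generally, let $V$ be a stationary random field such that the conditional law of $V_0$ given $(V_x)_{x\ne0}$ is almost surely not a point mass. Then, almost surely,
$$\lim_{t\to\pm\infty}t^{-2}\langle x^2\rangle_\psi(t)=0\qquad\text{for all }\psi\text{ with }|x|\psi\in\ell^2 .$$
Moreover, $\mathbb E\langle x^2\rangle_{\delta_0}(t)=o(t^2)$, and the current is orthogonal to the kernel of the Liouvillian.

**Theorem 2.** Let $d\ge1$, and let the $V_x$ be i.i.d. with a density that is bounded above and below by positive constants on a compact interval and vanishes outside it. Then there are $\alpha>0$ and $C<\infty$ such that
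$$\mathbb E\,\langle x^2\rangle_{\delta_0}(t)\le C\,t^{2-\alpha}\qquad(t\ge1).$$
Almost surely, $\langle x^2\rangle_{\delta_0}(t)=O(t^{2-\alpha/2})$. The current correlation measure $\Sigma$ of Section 2 satisfies $\Sigma\{|a-b|\le\eta\}\le C\eta^\alpha$.

Neither theorem involves a time average or an energy cutoff. Theorem 2 covers the uniform law on $[-\lambda,\lambda]$ for every $\lambda>0$, including the regime of [11]. We do not use [8] or [11]. The exponent $\alpha$ depends on $d$ and on the law, and we do not reach the diffusive value $\alpha=1$.

### Method

The notion of group velocity underlies the proof of ballistic transport for almost periodic potentials by Karpeshina, Lee, Shterenberg and Stolz [13]. They show that, to leading order, the position acts on a wave packet as $t$ times a group velocity that commutes with $H$. We use this notion to reach the opposite conclusion. The ergodic theorem supplies the velocity operator, and shows that it is the same in the past and in the future. Changing one value of the potential then forces this operator to preserve the cyclic subspace of that site. By time reversal it must vanish. The use of cyclic subspaces and rank-one perturbations is in the spirit of Jakšić and Last [14].

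Theorem 2 comes from a quantitative version of this argument, which yields a differential inequality of hole-filling type.

## 2. The current and its correlation measure

Inner products are antilinear in the first argument. Complex conjugates and real parts of vectors and operators are taken entrywise.

It suffices to treat one coordinate. Let $X$ be multiplication by $x_j$, and let $J=i[A,X]$ be the current. It is self-adjoint and independent of $V$, with $\|J\|\le2$ and $\bar J=-J$. By Duhamel's formula, $e^{-itH}$ preserves the domain $D(X)$, and on this domain
$$e^{itH}Xe^{-itH}=X+tQ_t,\qquad Q_t=\frac1t\int_0^te^{isH}Je^{-isH}\,ds. \tag{2.1}$$

We use the standard formalism of covariant operators [2, 15]. The essentially bounded, measurable, translation covariant families $B=(B_V)$ form a von Neumann algebra $\mathcal N$. It has the faithful normal tracial state $\tau(B)=\mathbb E\langle\delta_0,B\delta_0\rangle$. Let $L^2(\tau)$ be its completion in the norm
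$$\|B\|_2^2=\tau(B^*B)=\mathbb E\|B\delta_0\|^2=\|B^*\|_2^2.$$

Left and right multiplication by the spectral projections of $H$ are commuting projection-valued measures on $L^2(\tau)$. Apply their joint functional calculus to the vector $J$. For each bounded Borel function $k(a,b)$ we obtain $k[J]\in L^2(\tau)$, with
$$(f\otimes g)[J]=f(H)Jg(H),\qquad \|k[J]\|_2^2=\int|k|^2\,d\Sigma. \tag{2.2}$$
Here $\Sigma$ is a finite measure on $\mathbb R^2$, the current correlation measure. We write $\nu=a-b$.

We have $Q_t=k_t[J]$ with $k_t=(e^{it\nu}-1)/(it\nu)$. By dominated convergence,
$$Q_t\to Q:=\mathbf 1_{\{\nu=0\}}[J]\quad\text{in }L^2(\tau),\quad\text{both as }t\to+\infty\text{ and as }t\to-\infty. \tag{2.3}$$
The vector $Q$ is the projection of the current onto the kernel of the Liouvillian.

## 3. Proof of Theorem 1

Let $\Omega_0$ be the set of potentials for which the strong limits of $Q_t$ as $t\to+\infty$ and as $t\to-\infty$ exist and are equal.

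**Lemma 3.** $\mathbb P(\Omega_0)=1$, and the common limit is $Q$.

*Proof.* We use Lance's ergodic theorem [16]. If $\theta$ is an automorphism of $\mathcal N$ preserving $\tau$ and $B\in\mathcal N$, there is $\hat B\in\mathcal N$ with the following property. For each $\varepsilon>0$ there is a projection $e\in\mathcal N$ such that $\tau(1-e)<\varepsilon$ and
$$\Big\|\Big(\frac1n\sum_{k=0}^{n-1}\theta^kB-\hat B\Big)e\Big\|\to0.$$

Take $\theta=e^{\pm iH}(\cdot)e^{\mp iH}$ and $B=Q_{\pm1}$. The averages are $Q_{\pm n}$, so
$$\mathbb E\limsup_n\|(Q_{\pm n}-\hat B_\pm)\delta_0\|^2\le C\,\mathbb E\|(1-e)\delta_0\|^2\le C\varepsilon.$$
Thus $Q_{\pm n}\delta_0\to\hat B_\pm\delta_0$ almost surely. Covariance and $\|Q_t\|\le2$ give strong convergence. Since $\|Q_t-Q_{\lfloor t\rfloor}\|=O(1/|t|)$, the convergence holds along real times. Finally, $\hat B_+=\hat B_-=Q$ by (2.3). ∎

The main step is deterministic.

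**Proposition 4.** Let $V,V'\in\Omega_0$ with $V'-V=\beta\mathbf 1_{\{0\}}$ and $\beta\ne0$. Then the limit $Q$ associated with $V$ satisfies $Q\delta_0=0$.

We need some classical facts about rank-one perturbations [17, 18]. Let $H,H'$ be the two operators. Let $\mu,\mu'$ be their spectral measures for $\delta_0$, and put $g(z)=\int(a-z)^{-1}d\mu(a)$.

1. The cyclic subspace $\mathcal C$ of $\delta_0$ is the same for $H$ and $H'$. It reduces both operators, and they coincide on $\mathcal C^\perp$.
2. The singular parts of $\mu$ and $\mu'$ are mutually singular (Aronszajn–Donoghue).
3. The wave operators $W_\pm=\operatorname{s-lim}_{t\to\pm\infty}e^{itH'}e^{-itH}P_{\rm ac}(H)$ exist. On $P_{\rm ac}(H)\mathcal C\cong L^2(\mu_{\rm ac})$, the operator $S=W_+^*W_-$ is multiplication by
$$S(E)=\frac{1+\beta g(E-i0)}{1+\beta g(E+i0)}.$$

For $\mu_{\rm ac}$-almost every $E$, the value $g(E+i0)$ is finite and has positive imaginary part. Hence $S(E)\ne1$ almost everywhere with respect to $\mu_{\rm ac}$.

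*Proof of Proposition 4.* The operator $Q$ is self-adjoint and commutes with $e^{-isH}$. Since $\overline{Q_t}=-Q_{-t}$, we have $\bar Q=-Q$.

By (2.1), $e^{itH}(X/t)e^{-itH}\to Q$ on the common core $D(X)$, and hence in the strong resolvent sense. Fix a bounded continuous function $f$ with $f(s)=s$ on $[-2,2]$. It follows that, for every $\psi\in\ell^2$,
$$\|f(X/t)e^{-itH}\psi-e^{-itH}Q\psi\|\to0\qquad(t\to\pm\infty). \tag{3.1}$$
The same holds for $H'$ and its limit $Q'$.

Let $\psi\in\mathcal C^\perp$. Then $e^{-itH}\psi=e^{-itH'}\psi$, so (3.1) gives $e^{-itH}Q\psi-e^{-itH'}Q'\psi\to0$. Let $\xi$ and $\xi'$ be the projections of $Q\psi$ and $Q'\psi$ onto $\mathcal C$. Then
$$\|e^{-itH}\xi-e^{-itH'}\xi'\|\to0\qquad(t\to\pm\infty). \tag{3.2}$$

We claim that $\xi=0$. Write $\langle\xi,e^{-isH}\xi\rangle=\langle e^{-itH}\xi,e^{-i(t+s)H}\xi\rangle$ and let $t\to\infty$. By (3.2), the spectral measure of $\xi$ for $H$ equals that of $\xi'$ for $H'$. This measure is absolutely continuous with respect to both $\mu$ and $\mu'$. By fact 2, it has no singular part.

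Now (3.2) says that $W_+\xi=\xi'=W_-\xi$. Therefore $S\xi=\xi$, and fact 3 gives $\xi=0$.

We have shown that $Q\mathcal C^\perp\subset\mathcal C^\perp$. By self-adjointness, $Q\delta_0\in\mathcal C$. On the other hand, for each real bounded Borel function $h$, the operator $h(H)Q$ is self-adjoint and has purely imaginary entries. Its diagonal entries vanish, so $\langle h(H)\delta_0,Q\delta_0\rangle=0$. Thus $Q\delta_0\perp\mathcal C$, and $Q\delta_0=0$. ∎

*Proof of Theorem 1.* For almost every $(V_x)_{x\ne0}$, the set of values of $V_0$ for which $V\in\Omega_0$ has conditional probability one. By hypothesis, this set has at least two points. Proposition 4 gives $Q\delta_0=0$ almost surely, and covariance gives $Q=0$. All assertions now follow from Lemma 3, (2.1) and (2.3). ∎

## 4. A one-site estimate

From now on we assume the hypotheses of Theorem 2. After a shift of the energy, the single-site law $\rho$ has support $I=[-\lambda,\lambda]$. The spectrum lies in $[-E_*,E_*]$, where $E_*=2d+\lambda$. Define
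$$m(\eta)=\int\frac{\eta^2}{\nu^2+4\eta^2}\,d\Sigma,\qquad\text{so that}\qquad \eta m'(\eta)=\int\frac{2\eta^2\nu^2}{(\nu^2+4\eta^2)^2}\,d\Sigma.$$
Our goal is the inequality $m\le C\eta m'+C\eta^2$.

Let $z=E+i\eta$ with $0<\eta\le1$. Put
$$R=(H-z)^{-1},\qquad G(x,y)=\langle\delta_x,R\delta_y\rangle=G(y,x),\qquad K=R^*JR.$$
Since $[X,R]=-iRJR$ and $R$ is normal,
$$Y_x:=\|K\delta_x\|^2=\sum_y(y_j-x_j)^2|G(x,y)|^2. \tag{4.1}$$
Write $p=|a-z|^2$ and $q=|b-z|^2$. Then $\int (pq)^{-1}dE=2\pi\eta^{-1}(\nu^2+4\eta^2)^{-1}$, so (2.2) gives
$$\eta^3\int_{\mathbb R}\mathbb E\,Y_0\,dE=2\pi m(\eta). \tag{4.2}$$

Define the self-energy $\Gamma_x$ by $G(x,x)=(V_x-\Gamma_x)^{-1}$. It does not depend on $V_x$, and $\operatorname{Im}\Gamma_x>0$. Given $\delta\in(0,1)$, call the site $x$ **good** if $\Gamma=\Gamma_x$ satisfies
$$|\Gamma|\le1/\delta\qquad\text{and}\qquad\operatorname{Im}\Gamma\ge\delta\operatorname{dist}(\Gamma,I). \tag{4.3}$$
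The second condition is automatic when $\operatorname{Re}\Gamma\in I$. At a good site, varying $V_x$ changes the phase of $G(x,x)$ by a definite amount.

**Lemma 5.** If $\operatorname{Im}\Gamma>0$ and (4.3) holds, then for all $w\in\mathbb C$,
$$\int\Big|\frac w{v-\Gamma}\Big|^2d\rho(v)\le C_\delta\int\Big(\operatorname{Re}\frac w{v-\Gamma}\Big)^2d\rho(v).$$

*Proof.* Assume $|w|=1$. Let $v_0$ be the point of $I$ nearest to $\Gamma$, and write $\Gamma=v_0+r\zeta$ with $|\zeta|=1$. Then $0<r\le1/\delta$ and $\operatorname{Im}\zeta\ge\delta$. Since $|v-\Gamma|\ge\max(r,|v-v_0|)$ on $I$, the left side is at most $C/r$.

The interval $I$ contains an interval of length $\delta\lambda r$ with endpoint $v_0$. So, for one choice of sign, the integral on the right is at least
$$\frac cr\int_0^{\delta\lambda}\Big(\operatorname{Re}\frac w{\pm s-\zeta}\Big)^2ds.$$
The last integral is continuous in $(w,\zeta)$, which ranges over a compact set. It never vanishes, because $\arg(\pm s-\zeta)$ is not constant. Hence it is bounded below. ∎

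**Proposition 6.** For each $\delta$ and all $0<\eta\le1$,
$$\eta^3\int_{\mathbb R}\mathbb E\big[Y_0\mathbf 1_{\{0\text{ good}\}}\big]\,dE\le C_\delta\,\eta m'(\eta).$$

*Proof.* We first bound the real part of $K$. Since $\bar R=R^*$ and $\bar J=-J$,
$$\operatorname{Re}K=\tfrac12(R^*JR-RJR^*)=\frac{i\eta\nu}{pq}[J].$$
Define $D\in\mathcal N$ by
$$D=R\int_0^\infty e^{-s|H-z|^2}\,i\eta[H,J]\,e^{-s|H-z|^2}ds=\frac{i\eta\nu}{(a-z)(p+q)}[J].$$
The identity $\frac1{pq}=\frac1{p(p+q)}+\frac1{q(p+q)}$ shows that $\operatorname{Re}K=R^*D+D^*R$. The entry $K(0,0)$ is real because $K$ is self-adjoint. Therefore
$$\|\operatorname{Re}K\|_2\le2\eta^{-1}\|D\|_2,\qquad|K(0,0)|\le2\|R\delta_0\|\,\|D\delta_0\|. \tag{4.4}$$
Also $p+q\ge(\nu^2+4\eta^2)/2$ and $\int p^{-1}dE=\pi/\eta$. By (2.2),
$$\eta\int_{\mathbb R}\|D\|_2^2\,dE\le2\pi\,\eta m'(\eta). \tag{4.5}$$

Next, fix $(V_x)_{x\ne0}$. Let $R^\circ$ be the resolvent of the restriction of $H$ to $\mathbb Z^d\setminus\{0\}$, extended by zero. Put $\varphi=\delta_0-R^\circ A\delta_0$ and $g=(V_0-\Gamma_0)^{-1}$. The Schur complement formula and the identity $\operatorname{Im}G(0,0)=\eta\|R\delta_0\|^2$ give
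$$R=R^\circ+g\,\varphi\varphi^{T},\qquad R\delta_0=g\varphi,\qquad\operatorname{Im}g=\eta|g|^2\|\varphi\|^2.$$
The real number
$$\kappa=\frac{\langle\varphi,J\varphi\rangle}{\eta\|\varphi\|^2}=\frac{K(0,0)}{\eta\|R\delta_0\|^2}$$
does not depend on $V_0$, and
$$K\delta_0=g\,\overline{R^\circ}J\varphi+\kappa(\operatorname{Im}g)\bar\varphi.$$
Using $(\operatorname{Im}g)\bar\varphi=-ig\operatorname{Re}\varphi+i\operatorname{Re}(g\varphi)$, we obtain
$$K\delta_0=g\,u+i\kappa\operatorname{Re}(R\delta_0),\qquad u=\overline{R^\circ}J\varphi-i\kappa\operatorname{Re}\varphi. \tag{4.6}$$

The vector $u$ does not depend on $V_0$, and $\operatorname{Re}(gu)=(\operatorname{Re}K)\delta_0$. By (4.4), the term $i\kappa\operatorname{Re}(R\delta_0)$ has norm at most $2\eta^{-1}\|D\delta_0\|$.

The event that $0$ is good does not depend on $V_0$. On this event, apply Lemma 5 to each component of $u$, and then average over the other sites. This gives
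$$\mathbb E\big[Y_0\mathbf 1_{\{0\text{ good}\}}\big]\le C_\delta\|\operatorname{Re}K\|_2^2+8\eta^{-2}\|D\|_2^2\le C'_\delta\,\eta^{-2}\|D\|_2^2.$$
Now use (4.5). ∎

## 5. Good sites control the Green function

To remove the indicator in Proposition 6, it is not enough that good sites have positive probability. The expectation of $Y_0$ could be carried by rare configurations. The following local estimate deals with this. Write $\mathbb E_\Lambda$ for the average over $(V_x)_{x\in\Lambda}$.

**Proposition 7.** Let $0<E_0<E_*$. There are $\delta>0$ and a cube $\Lambda=\{-L,\dots,L\}^d$ with the following property. For each $\varepsilon>0$ there is $C_\varepsilon$ such that
$$\mathbb E_\Lambda|G(0,y)|^2\le\varepsilon\sum_{x\in\Lambda}\mathbb E_\Lambda|G(x,y)|^2+C_\varepsilon\sum_{x\in\Lambda}\mathbb E_\Lambda\big[|G(x,y)|^2\mathbf 1_{\{x\text{ good}\}}\big]$$
for all $|E|\le E_0$, $0<\eta\le1$, $y\notin\Lambda$, and all values of the potential outside $\Lambda$.

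No constant in this section depends on $z$, on $y$, or on the potential outside $\Lambda$.

### 5.1 Complex potentials

Let $N=|\Lambda|$ and $v=(V_x)_{x\in\Lambda}$. We allow complex $v$ with $\operatorname{Im}v_x\le0$ for all $x$, and write $H_v,R_v,G_v$. For a scalar $s$, the notation $v+s$ means that $s$ is added to every coordinate. The norm of $\ell^2(\Lambda)$ is $\|\cdot\|_\Lambda$.

Let $v$ be real, $\gamma>0$ and $u=R_{v-i\gamma}f$. Then $\operatorname{Im}\langle f,u\rangle=\gamma\|u\|_\Lambda^2+\eta\|u\|^2$. Hence
$$\|\mathbf 1_\Lambda R_{v-i\gamma}\mathbf 1_\Lambda\|\le\frac1\gamma,\qquad\gamma\sum_{x'\in\Lambda}|G_{v-i\gamma}(x,x')|^2\le\operatorname{Im}G_{v-i\gamma}(x,x). \tag{5.1}$$

Put $Z(v)=\det(1+\mathbf 1_\Lambda R_{0}\mathbf 1_\Lambda\operatorname{diag}v)$, a determinant on $\ell^2(\Lambda)$. It does not vanish when all $\operatorname{Im}v_x\le0$, because $H_v-z$ is then invertible. By the resolvent identity and Cramer's rule, each entry $G_v(x,x')$ with $x\in\Lambda$ and $x'\in\mathbb Z^d$ has the form $P(v)/Z(v)$. Both $P$ and $Z$ have degree at most one in each variable.

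**Lemma 8.** Let $h=P/Z$ be such an entry, and let $B\subset\mathbb R^N$ be a closed axis-parallel cube of side $\gamma$. Put $[h]_B=\max_B|P|/\max_B|Z|$.

(a) For $v\in B$, we have $|h(v-i\gamma)|\le C_N[h]_B$.

(b) For each $\theta>0$ there is $C=C(N,\theta)$ such that $C^{-1}[h]_B\le|h|\le C[h]_B$ on $B$, outside a set of measure at most $\theta|B|$.

*Proof.* Rescale so that $B=[0,1]^N$.

(a) Equivalence of norms gives $|P(v-i)|\le C_N\max_B|P|$. Fix all variables but one in the closed lower half-plane. In the remaining variable $s$, the function $Z$ is either constant or a multiple of $s-\zeta$ with $\operatorname{Im}\zeta>0$. For $s,s'\in[0,1]$,
$$|s'-\zeta|\le|s-\zeta|+1\le2|s-i-\zeta|.$$
Changing one coordinate at a time gives $\max_B|Z|\le2^N|Z(v-i)|$. This proves (a).

(b) The polynomials of degree at most one in each variable with $\max_B|P|=1$ form a compact set. Each has a zero set of measure zero in $B$. So $|\{v\in B:|P(v)|<s\}|\to0$ as $s\to0$, uniformly over this set. Apply this to $P$ and to $Z$, after normalizing. The case $P\equiv0$ is trivial. ∎

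### 5.2 Choice of $\Lambda$ and $\delta$

The next lemma is related to Wegner's lower bound on the density of states.

**Lemma 9.** There are $L\ge2$, $0<\delta\le1/(2\lambda)$ and $c_0>0$ such that, for all $|E|\le E_0$ and $0<\eta\le1$,
$$|\{v\in I^\Lambda:0\text{ is good}\}|\ge c_0|I^\Lambda|.$$

*Proof.* Let $r=\min\{1,\lambda/3,(E_*-E_0)/4\}$. For each $E$, choose a real number $v_*$ with $|v_*|\le\lambda-3r$ and $|E-v_*|\le2d-r$.

The spectral measure of $\delta_0$ for $A$ is the $d$-fold convolution of the arcsine law on $[-2,2]$. Its density is bounded below on compact subsets of $(-2d,2d)$. So there is $c_1>0$ with
$$\operatorname{Im}\langle\delta_0,(A-\zeta)^{-1}\delta_0\rangle\ge2c_1\qquad(|\operatorname{Re}\zeta|\le2d-r,\ \ 0<\operatorname{Im}\zeta\le2).$$

Let $\omega(w)$ be the harmonic measure of $\mathbb R\setminus[-2/r,2/r]$ seen from a point $w$ of the upper half-plane. There is $c_2\in(0,1)$ such that $\omega(w)\ge c_2$ whenever $\operatorname{Im}w\ge c_1$. Also $\omega(w)\le r\operatorname{Im}w$ whenever $|w|\le1/r$. Set
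$$\gamma=c_2r/4,\qquad\delta=\min\{c_2/8,\,1/(2\lambda)\}.$$

*Claim 1.* If $L$ is large and $r'\in(0,r]$ is small, then every real $v$ with $\max_x|v_x-v_*|\le r'$ satisfies $\operatorname{Im}G_{v-i\gamma}(0,0)\ge c_1$.

Let $\zeta=z-v_*+i\gamma$ and $u=(A-\zeta)^{-1}\delta_0$. Let $u_L$ be $u$ cut off to $\{-L+1,\dots,L-1\}^d$. Then
$$(H_{v-i\gamma}-z)u_L=\delta_0+e,\qquad e=(A-\zeta)(u_L-u)+(v-v_*)u_L,$$
and $e$ is supported in $\Lambda$. By (5.1), $|G_{v-i\gamma}(0,0)-u(0)|\le\|e\|/\gamma$. Since $\zeta$ stays in a compact subset of the upper half-plane, $\|e\|\to0$ uniformly as $L\to\infty$ and $r'\to0$. This proves the claim. Fix such $L$ and $r'$.

*Claim 2.* If $v$ is real, $|v_0|\le\lambda-r$ and $0$ is not good, then $\omega(g)\le2\delta$, where $g=G_v(0,0)$.

If $|\Gamma_0|>1/\delta$, then $|g|\le2\delta\le1/r$. Otherwise $\operatorname{Im}\Gamma_0<\delta\operatorname{dist}(\Gamma_0,I)$. In that case $\operatorname{Re}\Gamma_0\notin I$, so $|g|\le1/r$ and
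$$\operatorname{Im}g=\frac{\operatorname{Im}\Gamma_0}{|v_0-\Gamma_0|^2}\le\frac\delta r.$$
In both cases $\omega(g)\le r\operatorname{Im}g\le2\delta$.

Now take $v$ as in Claim 1. The function $s\mapsto\omega(G_{v+s}(0,0))$ is bounded and harmonic for $\operatorname{Im}s<0$, and continuous up to the real line. For real $|s|\le r$, all coordinates of $v+s$ lie in $[-\lambda+r,\lambda-r]$. The Poisson formula at $s=-i\gamma$ and the two claims give
$$c_2\le\frac\gamma r+2\delta+\frac1{\pi\gamma}\,\big|\{s\in[-r,r]:0\text{ is good at }v+s\}\big|.$$
So the last set has measure at least $\pi\gamma c_2/2$. Integrating over these $v$, we get
$$2r\,|\{v\in I^\Lambda:0\text{ is good}\}|\ge(2r')^N\pi\gamma c_2/2.\qquad∎$$

### 5.3 Proof of Proposition 7

Fix $\Lambda$ and $\delta$ from Lemma 9. Put $\psi_v=R_v\delta_y$. For $v\in I^\Lambda$, let $f_x(v)=|\psi_v(x)|\mathbf 1_{\{x\text{ good}\}}$, and extend $f_x$ by zero to $\mathbb R^N$. Define
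$$\mathcal T=\int_{I^\Lambda}\|\psi_v\|_\Lambda^2\,dv,\qquad\mathcal G=\sum_{x\in\Lambda}\int f_x^2\,dv,\qquad b=\min_{v\in I^\Lambda}\|\psi_v\|_\Lambda.$$
The density of $\rho$ is bounded above and below on $I$. So it suffices to prove, for every $\varepsilon>0$, that
$$\int_{I^\Lambda}|\psi_v(0)|^2dv\le3\varepsilon\mathcal T+C_\varepsilon\mathcal G. \tag{5.2}$$

We will use the resolvent identity
$$\psi_w=\psi_{w'}+R_w(w'-w)\mathbf 1_\Lambda\psi_{w'}. \tag{5.3}$$
If $b=0$, it shows that every $\psi_v$ vanishes on $\Lambda$, and there is nothing to prove. So assume $b>0$, and put $n(v)=\|\psi_v\|_\Lambda/b$. Note that $b^2|I^\Lambda|\le\mathcal T$.

For a large number $M$, split $I^\Lambda$ into three sets:
$$U_1=\{|\psi_v(0)|^2\le\varepsilon\|\psi_v\|_\Lambda^2\},\qquad U_2=\{n(v)>M\}\setminus U_1,\qquad U_3=\{n(v)\le M\}\setminus U_1.$$
The set $U_1$ contributes at most $\varepsilon\mathcal T$ to (5.2).

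**The set $U_2$.** In this part, constants may depend on $\varepsilon$ but not on $M$. Let $v\in U_2$ and $n=n(v)$.

Since $y\notin\Lambda$, the equation $(H_v-z)\psi_v=0$ holds on $\Lambda$. At the site $e_1$, it expresses $\psi_v(0)$ as a linear combination, with bounded coefficients, of values at sites of $\Lambda$ with $x_1\ge1$. At $-e_1$, it does the same with sites satisfying $x_1\le-1$. Counting the origin, we find **three distinct sites** $x\in\Lambda$ with
$$|\psi_v(x)|\ge\sigma\|\psi_v\|_\Lambda=\sigma nb, \tag{5.4}$$
where $\sigma>0$ is a constant. Take $M\ge8/\sigma$, and fix one such $x$.

Apply (5.3) with $w'$ a point where the minimum $b$ is attained. By (5.1),
$$\|\psi_{v-i\gamma}\|_\Lambda\le b(2+2\lambda/\gamma)\qquad(\gamma>0).$$
At $\gamma_1=8\lambda/(\sigma n)\le\lambda$, the right side is at most $\sigma nb/2\le|\psi_v(x)|/2$. By continuity there is $\gamma\in(0,\gamma_1]$ with
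$$|\psi_{v-i\gamma}(x)-\psi_v(x)|=\tfrac12|\psi_v(x)|.$$
By (5.3), $\psi_{v-i\gamma}-\psi_v=i\gamma R_{v-i\gamma}\mathbf 1_\Lambda\psi_v$. By Cauchy–Schwarz and (5.1), the left side of the last display is therefore at most $(\gamma\operatorname{Im}G_{v-i\gamma}(x,x))^{1/2}\|\psi_v\|_\Lambda$. Together with (5.4), this gives
$$|\psi_{v-i\gamma}(x)|\ge\tfrac12|\psi_v(x)|,\qquad|G_{v-i\gamma}(x,x)|\ge\frac{\sigma^2}{4\gamma}.$$

Choose a cube $B$ of side $\gamma$ with $v\in B\subset I^\Lambda$. Apply Lemma 8 to both functions, with $\theta=1/4$. On a subset of $B$ of measure at least $|B|/2$, the points $w$ satisfy
$$|\psi_w(x)|\ge c|\psi_v(x)|,\qquad|G_w(x,x)|\ge c/\gamma.$$
The second inequality means $|\Gamma_x(w)-w_x|\le\gamma/c$. Hence $|\Gamma_x(w)-v_x|\le C_1/n$ for a constant $C_1$.

Suppose that $\operatorname{dist}(v_x,\partial I)\ge C_1/n$. Then $|\Gamma_x(w)|\le\lambda$ for all these $w$. In particular $\operatorname{Re}\Gamma_x(w)\in I$, so $x$ is good at $w$. It follows that
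$$|\psi_v(0)|\le\sigma^{-1}|\psi_v(x)|\le\frac C{|B|}\int_Bf_x\le Cf_x^*(v),$$
where $f_x^*$ is the uncentered Hardy–Littlewood maximal function over cubes.

Thus each $v\in U_2$ satisfies at least one of the following:

- $|\psi_v(0)|\le C\max_{x\in\Lambda}f_x^*(v)$;
- three distinct coordinates of $v$ lie within $C_1/n(v)$ of $\partial I$.

By the $L^2$ maximal theorem, points of the first kind contribute at most $C\mathcal G$ to (5.2). Points of the second kind with $2^kM<n(v)\le2^{k+1}M$ form a set of measure at most $C(2^kM)^{-3}$. So points of the second kind contribute at most
$$C\sum_{k\ge0}(2^{k+1}Mb)^2(2^kM)^{-3}\le C'\mathcal T/M.$$
Fix $M$ so large that this is at most $\varepsilon\mathcal T$.

**The set $U_3$.** Let $h(v)=\psi_v(0)$ and $B=I^\Lambda$. Lemma 9 and Lemma 8(b) with $\theta=c_0/2$ give $[h]_B^2\le C\mathcal G$. Apply Lemma 8(b) again with $\theta=\varepsilon/M^2$. On the part of the exceptional set that lies in $U_3$, use $|h|\le Mb$. We obtain
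$$\int_{U_3}|h|^2dv\le C_\varepsilon[h]_B^2+\theta|B|M^2b^2\le C'_\varepsilon\mathcal G+\varepsilon\mathcal T.$$

Adding the three contributions proves (5.2). ∎

## 6. Proof of Theorem 2

**Energies near or beyond the edges.** We use the known dynamical localization at the spectral edges for bounded, compactly supported densities [3, 4, 19]. It states that there are $E_1\in(0,E_*)$ and $c,C>0$ such that the spectral projection $\Pi=\mathbf 1_{\{|H|\ge E_1\}}$ satisfies
$$\mathbb E\sup_t|\langle\delta_x,e^{-itH}\Pi\delta_0\rangle|\le Ce^{-c|x|}.$$
The upper edge reduces to the lower one by conjugating with $(-1)^{x_1+\dots+x_d}$ and replacing $V$ by $-V$.

These matrix elements are bounded by one, so $\sup_t\mathbb E\|Xe^{-itH}\Pi\delta_0\|^2<\infty$. By Plancherel's theorem,
$$\int_{\mathbb R}\mathbb E\|XR\Pi\delta_0\|^2dE=2\pi\int_0^\infty e^{-2\eta t}\,\mathbb E\|Xe^{-itH}\Pi\delta_0\|^2dt\le C/\eta.$$

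Let $E_0=(E_1+E_*)/2$, and choose $\chi\in C_c^\infty(-E_0,E_0)$ equal to one on $[-E_1,E_1]$. For $|E|>E_0$, put $F_z(a)=\chi(a)/(a-z)$. Then $R(1-\Pi)=F_z(H)(1-\Pi)$. Fourier inversion and (2.1) give
$$\|F_z(H)\|+\|[X,F_z(H)]\|\le C\int(1+|t|)|\hat F_z(t)|\,dt\le\frac C{1+|E|}.$$
Also $\mathbb E\|X(1-\Pi)\delta_0\|^2=\mathbb E\|X\Pi\delta_0\|^2<\infty$. Hence $\mathbb E\|XR(1-\Pi)\delta_0\|^2\le C/(1+E^2)$ for $|E|>E_0$. Since $Y_0=\|XR\delta_0\|^2$, we conclude that
$$\eta^3\int_{|E|>E_0}\mathbb E\,Y_0\,dE\le C\eta^2. \tag{6.1}$$

**The remaining energies.** Let $|E|\le E_0$. Multiply the inequality of Proposition 7 by $y_j^2$, sum over $y\notin\Lambda$, and take expectations. By (4.1), for $x\in\Lambda$,
$$\sum_yy_j^2|G(x,y)|^2\le2Y_x+2L^2\|R\delta_x\|^2,\qquad\sum_{y\in\Lambda}y_j^2|G(0,y)|^2\le L^2\|R\delta_0\|^2.$$
Translation invariance now gives
$$\mathbb E\,Y_0\le2\varepsilon N\,\mathbb E\,Y_0+C_\varepsilon\,\mathbb E\big[Y_0\mathbf 1_{\{0\text{ good}\}}\big]+C_\varepsilon\,\mathbb E\|R\delta_0\|^2.$$
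Take $\varepsilon=1/(4N)$. Since $Y_0\le4\eta^{-4}$, the first term on the right is finite and can be absorbed into the left side. Integrate over $E$, using Proposition 6 and $\int\|R\delta_0\|^2dE=\pi/\eta$. This yields
$$\eta^3\int_{|E|\le E_0}\mathbb E\,Y_0\,dE\le C\eta m'(\eta)+C\eta^2. \tag{6.2}$$

**Conclusion.** Combine (4.2), (6.1) and (6.2). Since $m'\ge0$, there is $\alpha\in(0,1]$ such that
$$\alpha\,m(\eta)\le\eta m'(\eta)+C\eta^2\qquad(0<\eta\le1).$$
Thus $(\eta^{-\alpha}m)'\ge-C\eta^{1-\alpha}$. Integrating from $\eta$ to $1$ gives
$$m(\eta)\le C\eta^\alpha.$$
In particular, $\Sigma\{|\nu|\le\eta\}\le5m(\eta)\le C\eta^\alpha$. For $t\ge1$, (2.1) and (2.2) give
$$\mathbb E\|Xe^{-itH}\delta_0\|^2=\int\frac{|e^{it\nu}-1|^2}{\nu^2}\,d\Sigma\le\int\min\Big(t^2,\frac4{\nu^2}\Big)d\Sigma\le8t^2m(1/t)\le Ct^{2-\alpha}.$$
Summing over the coordinates proves the bound in expectation.

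Finally, $t\mapsto\|Xe^{-itH}\delta_0\|$ is $2$-Lipschitz by (2.1). For $T=2^k$, choose a grid of $O(T^{\alpha/4})$ points in $[T,2T]$ with spacing at most $T^{1-\alpha/4}$. By Markov's inequality, the probability that the function exceeds $T^{1-\alpha/4}$ at some grid point is $O(T^{-\alpha/4})$. The Borel–Cantelli lemma gives $\|Xe^{-itH}\delta_0\|=O(t^{1-\alpha/4})$ almost surely. ∎
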